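\documentclass[10pt]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{example}[1][Example]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Local limits on non-amenable groups]{Twisted measures and the local limit theorem on non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $n^{3/2}\rho^{-n}p_n(x,y)$ converges for every symmetric aperiodic random walk on every countable non-amenable group, and we identify the limit. This characterizes the walks that obey the $n^{-3/2}$ law, known for hyperbolic groups by work of Gou\"ezel, with no hypothesis on the geometry of the group or on moments. We also prove that ratio limits exist whenever the derivative of the Green function diverges at the spectral radius, answering for symmetric walks a question of Woess (\textit{Ratio limits and Martin boundary}, 2021). Our boundary measures resemble the twisted measures of Dougall (\textit{Discrete group extensions of countable Markov shifts and pressure gap}, 2021). Two examples close the note.
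\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Precise asymptotics for random walks on non-amenable groups have been obtained one class of groups at a time. The law $p_n(x,y)\sim C(x,y)\rho^nn^{-3/2}$ holds for finitely supported walks on free groups \cite{Lalley}, for symmetric ones on hyperbolic groups \cite{GouezelLalley}, \cite{Gouezel}, and for spectrally non-degenerate ones on relatively hyperbolic groups \cite{Dussaule}. It can fail on free products \cite{Cartwright}, even by a logarithmic factor \cite{DPT}. In this note we determine when it holds on an arbitrary non-amenable group, and we compute the constant.

Let $\Gamma$ be a countable non-amenable group with identity $e$. Let $\mu$ be a symmetric probability on $\Gamma$ whose support generates $\Gamma$. We always assume that $\mu$ is aperiodic, that is, $\mu^{\ast m}(e)>0$ for some odd $m$. Write $p_n(x,y)=\mu^{\ast n}(x^{-1}y)$, and let $P$ be the operator on $\ell^2(\Gamma)$ with kernel $p_1$. By Kesten's criterion \cite{Kesten} the spectral radius $\rho=\|P\|$ is less than $1$. For $\rho\le\lambda\le1$ the Green function is
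$$
G_\lambda(x,y)=\sum_{n=0}^\infty\lambda^{-n-1}p_n(x,y),\qquad G_\lambda(x)=G_\lambda(e,x).
$$
Powers of kernels denote composition, while powers of functions are pointwise. Set
$$
B_\lambda=G_\lambda^2(e,e)=\sum_xG_\lambda(x)^2,\qquad T_\lambda=G_\lambda^3(e,e).
$$
We call $\mu$ \emph{divergent} if $B_\rho=\infty$, equivalently if $\sum_n n\rho^{-n}p_n(e,e)=\infty$, and \emph{convergent} otherwise. For $\lambda>\rho$ we have the matrix coefficient $\Upsilon_\lambda(x)=G_\lambda^2(e,x)/B_\lambda$. We will see that it increases to a limit $\Upsilon(x)\in(0,1]$ as $\lambda\downarrow\rho$.

\begin{theorem}\label{theorem:llt}
For all $x,y\in\Gamma$ the sequence $n^{3/2}\rho^{-n}p_n(x,y)$ converges. If $\mu$ is convergent the limit is $0$. If $\mu$ is divergent then
$$
\lim_{n\to\infty}n^{3/2}\rho^{-n}p_n(x,y)=\frac{\rho^{3/2}}{2\sqrt{\pi V}}\,\Upsilon(x^{-1}y),
$$
where $V\in(0,\infty]$ is the boundary integral of Definition \ref{def:volume}.
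\end{theorem}

The number $V$ plays the part of the total mass of a Bowen--Margulis measure, and its finiteness is a form of positive recurrence. Boundedness of the sequence is predicted by a folklore conjecture recorded by Tang \cite[Conjecture 1.1]{Tang}, who verifies it for certain non-unimodular graphs. Our concern is the existence and value of the limit. In particular, a crude estimate along a subsequence always improves to an exact asymptotic.

\begin{corollary}\label{cor:equiv}
The following are equivalent.
\begin{enumerate}[(i)]
\item For all $x,y$ there is $C(x,y)>0$ with $p_n(x,y)\sim C(x,y)\rho^nn^{-3/2}$.
\item $\limsup_{n}n^{3/2}\rho^{-n}p_n(e,e)>0$.
\item $\mu$ is divergent and $\liminf_{\lambda\downarrow\rho}T_\lambda/B_\lambda^3<\infty$.
\end{enumerate}
\end{corollary}

The comparison of $T_\lambda$ with $B_\lambda^3$ is due to Gou\"ezel and Lalley \cite{GouezelLalley}. In \cite{GouezelLalley}, \cite{Gouezel} and \cite{Dussaule} the passage from such a comparison to an asymptotic relies on Ancona inequalities, a symbolic coding and transfer operators. None of these is available for a general group.

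We turn to ratio limits. Symmetric walks on amenable groups have them \cite{Avez}. For non-amenable groups they have mostly been read off from local limit theorems; see \cite{DDG}, \cite{DGP}. Woess \cite[Question 7.1(a)]{WoessRatio} asked under which general conditions one has
\begin{equation}\label{eq:woess}
\lim_{n\to\infty}\frac{p_n(x,y)}{p_n(e,y)}=\lim_{\lambda\downarrow\rho}\frac{G_\lambda^2(x,y)}{G_\lambda^2(e,y)}\qquad\text{for all }x,y\in\Gamma.
\end{equation}
Dor-On, Dussaule and Gekhtman \cite{DDG} gave sufficient conditions for relatively hyperbolic groups, together with necessary conditions and an example where (\ref{eq:woess}) fails. For symmetric walks the answer is as follows.

\begin{theorem}\label{theorem:ratio}
If $\mu$ is divergent then both limits in (\ref{eq:woess}) exist and are equal to $\Upsilon(x^{-1}y)/\Upsilon(y)$. If $\mu$ is convergent then (\ref{eq:woess}) fails.
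\end{theorem}

\begin{example}[Example: Free products at the phase transition.]
There are divergent walks on free products whose return probabilities have order $\rho^nn^{-5/3}$ or $\rho^nn^{-3/2}(\log n)^{-1/2}$ \cite{DPT}. These have $V=\infty$. So Theorem \ref{theorem:ratio} reaches beyond the $n^{-3/2}$ regime.
\end{example}

We take the matrix coefficient $\Upsilon$ and the term \emph{twisted} from a similar construction of Dougall \cite{Dougall}, which builds on \cite{CDST}. There one treats the growth series of a group extension as a vector in $\ell^2(\Gamma)$, and uses it to twist a Patterson--Sullivan construction. The twisted measure has a matrix coefficient $\Upsilon$. It is then compared with an ordinary ergodic system, to which Kesten's criterion and the ergodic theorem apply. For a random walk the growth series is $G_\lambda$, and the twist gives the group element $x$ the weight $G_\lambda(x)^2/B_\lambda$. In \cite{Dougall} the comparison is made with the equilibrium state, and only when there is no pressure gap. Here there is a gap, and we need a different system. It is supplied by a theorem of matrix analysis: the entrywise square of an inverse $M$-matrix is an inverse $M$-matrix. This was conjectured by Neumann and proved by Chen \cite{Chen}; see also Dellacherie--Mart\'inez--San Mart\'in \cite{DMS}. It makes $G_\lambda(x)^2$ the Green function of a second random walk on $\Gamma$, and this walk takes the place of a symbolic coding.

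Section \ref{section:squares} constructs the second walk, and Section \ref{section:coefficients} shows that $\Upsilon_\lambda$ is monotone. In Section \ref{section:proof} we identify the twisted measure and prove the theorems, assuming a law of large numbers. That law is established in Sections \ref{section:naim} and \ref{section:lln}. Section \ref{section:context} contains examples.

\section{Green functions and their squares}\label{section:squares}

A function $h\ge0$ is \emph{$\lambda$-superharmonic} if $Ph\le\lambda h$. By irreducibility such a function is either strictly positive or identically zero; we call this the minimum principle. Let $\HH_\lambda$ be the set of $\lambda$-superharmonic functions with $h(e)=1$. It is compact for pointwise convergence, because $p_n(e,x)h(x)\le1$ for all $n$ and $x$. We write
$$
K_\lambda(x,y)=G_\lambda(x,y)^2,\qquad K_\lambda(x)=K_\lambda(e,x).
$$

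\subsection{Products of superharmonic functions}
We include a proof of the form of Chen's theorem that we need. It adapts the convexity argument of \cite{DMS}.

\begin{lemma}\label{lemma:product}
Let $\lambda>\rho$. Then $K_\lambda$ is a bounded operator on $\ell^2(\Gamma)$ with spectrum in $[1/2,\infty)$. If $u,v\in\ell^2(\Gamma)$ are $\lambda$-superharmonic then $K_\lambda^{-1}(uv)\ge0$.
\end{lemma}

\begin{proof}
The kernel $K_\lambda$ is symmetric with row sums $B_\lambda<\infty$, so it is bounded. The operator $G_\lambda=(\lambda-P)^{-1}$ has spectrum in $[1/2,\infty)$ and diagonal entries at least $1$. The Schur product theorem gives the claim on the spectrum of $K_\lambda$.

We may assume $u>0$. Fix a finite set $\Lambda\subset\Gamma$ and let $P_\Lambda$ be the restriction of $P$ to $\Lambda\times\Lambda$. Put $G^\Lambda=(\lambda-P_\Lambda)^{-1}$ and let $K^\Lambda$ be its entrywise square, which again has spectrum in $[1/2,\infty)$. With $D$ the diagonal matrix of the values $u(x)$, set $M=(\lambda-P_\Lambda)D^{-1}K^\Lambda$. For $x\ne y$ the Cauchy--Schwarz inequality gives
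$$
\lambda^2K^\Lambda(x,y)=\Big(\sum_{z\in\Lambda}P(x,z)G^\Lambda(z,y)\Big)^2\le\lambda u(x)\sum_{z\in\Lambda}P(x,z)\frac{K^\Lambda(z,y)}{u(z)},
$$
that is, $M(x,y)\le0$. The vector $w=G^\Lambda\one$ is strictly positive, and so is $w^{\top}M=\one^{\top}D^{-1}K^\Lambda$.

Let $\sigma_\Lambda=(K^\Lambda)^{-1}(uv)$. Then $M\sigma_\Lambda=(\lambda-P_\Lambda)v\ge0$. Suppose that $Z=\{\sigma_\Lambda<0\}$ is non-empty. The sum $\sum_{x\in Z}w(x)M(x,y)$ is positive for $y\in Z$ and non-positive for $y\notin Z$. Hence $\sum_{x\in Z}w(x)(M\sigma_\Lambda)(x)<0$, a contradiction. So $\sigma_\Lambda\ge0$.

Let $\Lambda\uparrow\Gamma$. We have $\|\sigma_\Lambda\|_2\le2\|uv\|_2$, so there is a weak limit point $\sigma\ge0$. Each row of $K^\Lambda$ increases to the corresponding row of $K_\lambda$, and so converges in $\ell^2$. Therefore $K_\lambda\sigma=uv$.
\end{proof}

\begin{proposition}\label{prop:square}
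There is $\eta>0$ such that the following holds for every $\lambda\in[\rho,1]$. The function $G_\lambda$ is finite, and
$$
K_\lambda=\kappa_\lambda\sum_{n=0}^\infty Q_\lambda^n,\qquad\kappa_\lambda=\frac{2\lambda G_\lambda(e)-1}{\lambda^2},\qquad Q_\lambda(x,y)=q_\lambda(x^{-1}y).
$$
Here $q_\lambda$ is a symmetric measure of total mass $1-\kappa_\lambda/B_\lambda$, with $q_\lambda(x)\ge\mu(x)^2$ and $\|Q_\lambda\|\le1-\eta$. As $\lambda\downarrow\rho$ we have $q_\lambda\to q_\rho$ pointwise. If $f,h$ are $\lambda$-superharmonic then $Q_\lambda(fh)\le fh$.
\end{proposition}

\begin{proof}
Suppose first that $\lambda>\rho$. Define $Q_\lambda=I-\kappa_\lambda K_\lambda^{-1}$, which is symmetric and invariant under left translations. The function
$$
u=\lambda G_\lambda(\cdot,e)-\delta_e=\sum_z\mu(z)G_\lambda(\cdot,z)
$$
is $\lambda$-superharmonic, and $u^2=\lambda^2(K_\lambda\delta_e-\kappa_\lambda\delta_e)$. Thus $\lambda^2q_\lambda=K_\lambda^{-1}(u^2)$. Write $u=\mu(z)G_\lambda(\cdot,z)+u'$, where $u'$ is $\lambda$-superharmonic, and expand the square. Lemma \ref{lemma:product} gives $q_\lambda(z)\ge\lambda^2q_\lambda(z)\ge\mu(z)^2$. Summing a row of $K_\lambda=\kappa_\lambda I+Q_\lambda K_\lambda$ gives the total mass.

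Apply Kesten's criterion to the probability proportional to $\mu^2$. It provides $\eta>0$, independent of $\lambda$, with
$$
\langle(I-Q_\lambda)\varphi,\varphi\rangle\ge\frac12\sum_{x,y}\mu(x^{-1}y)^2(\varphi(x)-\varphi(y))^2\ge\eta\|\varphi\|_2^2 .
$$
As $Q_\lambda$ has non-negative entries, $\|Q_\lambda\|\le1-\eta$. Then $G_\lambda(e)^2\le\|K_\lambda\|\le\kappa_\lambda/\eta$, so $G_\lambda(e)\le2/(\rho\eta)$. (The finiteness of $G_\rho$ is due to Guivarc'h \cite{Guivarch}.)

The operators $K_\lambda$ are therefore uniformly bounded above and below, and their entries increase as $\lambda\downarrow\rho$. So they converge strongly to $K_\rho$, and their inverses converge strongly to $K_\rho^{-1}$. This defines $Q_\rho$, and the assertions about $q_\rho$ follow. Its mass is read from $K_\rho=\kappa_\rho\sum_n Q_\rho^n$.

For the last statement with $\lambda>\rho$, apply Lemma \ref{lemma:product} to $\min(f,nG_\lambda(\cdot,e))$ and $\min(h,nG_\lambda(\cdot,e))$, and let $n\to\infty$. For $\lambda=\rho$, note that $f$ and $h$ are superharmonic for all larger parameters, and use Fatou's lemma.
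\end{proof}

In particular, $\mu$ is divergent exactly when $q_\rho$ is a probability.

\subsection{Potential theory of the second walk}
Fix $\lambda$ and suppress it from the notation. Put $L=(I-Q)/\kappa$. A finite function $F\ge0$ is \emph{excessive} if $QF\le F$. For a finite set $A$ let $K_A$ be the restriction of $K$ to $A\times A$. We extend $K_A^{-1}F$ by zero outside $A$, and set $R_AF=KK_A^{-1}F$. The following facts hold for any transient sub-Markov chain and any excessive $F$; see \cite[Chapter 8]{KSK} or \cite[Chapter 6]{WoessBook}.
\begin{itemize}
\item[(P1)] $F=K(LF)+\lim_nQ^nF$.
\item[(P2)] $K_A^{-1}F\ge0$, and $R_AF\le F$ with equality on $A$. The function $R_AF$ increases with $A$. Moreover $R_A\one(x)$ is the probability that the chain started at $x$ visits $A$, and for $x\in A$ the number $\kappa K_A^{-1}\one(x)$ is the probability that it never returns to $A$.
\item[(P3)] If $m\ge0$ has finite support and $Km\le F$ on that support, then $Km\le F$ everywhere.
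\end{itemize}
For excessive $F$ and $H$ put $\Theta_A(F,H)=\langle F,K_A^{-1}H\rangle$. This is symmetric in $F$ and $H$. It increases with $A$, since $\Theta_A(F,H)=\langle K_{A'}^{-1}F,R_AH\rangle$ for $A\subset A'$. Let $\Theta=\sup_A\Theta_A$ be the mutual energy. By (P2),
\begin{equation}\label{eq:energy}
\Theta(K\sigma,H)=\langle\sigma,H\rangle\qquad\text{for }\sigma\ge0\text{ with }K\sigma\text{ finite}.
\end{equation}
For $f,h\in\HH_\lambda$ define
$$
\theta(f,h)=\Theta(f^2,h^2)^{1/2},\qquad s(f,h)=L(fh)(e).
$$
Taking $A=\{x\}$, and using $Q(f^2)(e)\le1$ and $Q(h^2)(e)\le1$, we get
\begin{equation}\label{eq:basic}
\theta(f,h)\ge\frac{f(x)h(x)}{G(e)},\qquad s(f,h)\ge\frac1{2\kappa}\sum_wq(w)(f(w)-h(w))^2 .
\end{equation}
The second inequality is an equality when $f^2$ and $h^2$ are $Q$-harmonic. Finally, write $h_x=G(\cdot,x)/G(x)\in\HH_\lambda$. By (\ref{eq:energy}),
\begin{equation}\label{eq:thetax}
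\theta(h_x,f)=\frac{f(x)}{G(x)},\qquad\theta(h_x,h_y)=\frac{G(x,y)}{G(x)G(y)}.
\end{equation}
So $\theta$ is a version of the kernel of Na\"im \cite{Naim}.

\section{Matrix coefficients, monotonicity, divergence}\label{section:coefficients}

For non-zero $v\in\ell^2(\Gamma)$ write $\Upsilon^v(x)=\|v\|_2^{-2}\sum_yv(y)v(yx)$. If $v=\varphi(P)\delta_e$ for a real function $\varphi$, then $\Upsilon^v(x)=\varphi(P)^2(e,x)/\varphi(P)^2(e,e)$. In particular $\Upsilon_\lambda=\Upsilon^v$ for $v=G_\lambda\delta_e$, and so $\Upsilon_\lambda\le1$.

\begin{lemma}\label{lemma:comparison}
If $\lambda>\rho$ and $0\ne v\in\ell^2(\Gamma)$ is $\lambda$-superharmonic, then $\Upsilon^v\ge\Upsilon_\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:product} we have $v^2=K_\lambda\sigma$ with $\sigma\ge0$. Summing gives $\|v\|_2^2=B_\lambda\|\sigma\|_1$. By the Cauchy--Schwarz inequality,
$$
v(y)v(yx)\ge\sum_z\sigma(z)G_\lambda(z,y)G_\lambda(z,yx).
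$$
The sum over $y$ of the right-hand side is $\|\sigma\|_1G_\lambda^2(e,x)$.
\end{proof}

Taking $v=G_{\lambda'}\delta_e$ with $\rho<\lambda'<\lambda$ shows that $\Upsilon_\lambda$ increases as $\lambda$ decreases. This defines $\Upsilon$. \emph{From now on, symbols without the subscript $\lambda$ refer to $\lambda=\rho$.} We set
$$
\tau(x)=\Upsilon(x)/G(x),\qquad\delta_\lambda=G(e)-G_\lambda(e).
$$

\begin{corollary}\label{cor:upsilon}
We have $(\rho-P)\Upsilon=G(\cdot)/B$, which is read as $0$ if $\mu$ is divergent. Moreover, for all $n$, $x$ and $\lambda>\rho$,
\begin{align}
\sum_yq^{\ast n}(y)\Upsilon(y)&\le(1-\eta)^n,\label{eq:tempered}\\
K_\lambda(x)&\ge(1-2\delta_\lambda\tau(x))K(x).\label{eq:convex}
\end{align}
\end{corollary}

\begin{proof}
For the first claim let $\lambda\downarrow\rho$ in $(\lambda-P)\Upsilon_\lambda=G_\lambda(\cdot)/B_\lambda$. Inequality (\ref{eq:tempered}) follows from $\sum_yq^{\ast n}(y)\Upsilon^v(y)=\langle Q^nv,v\rangle/\|v\|_2^2$. Finally,
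$$
-\frac{d}{d\lambda}G_\lambda(x)=B_\lambda\Upsilon_\lambda(x)\le B_\lambda\Upsilon(x)=-\Upsilon(x)\frac d{d\lambda}G_\lambda(e).
$$
Integration gives $G_\lambda(x)\ge(1-\delta_\lambda\tau(x))G(x)$, which implies (\ref{eq:convex}).
\end{proof}

\section{The twisted measure and the proofs of Theorems \ref{theorem:llt} and \ref{theorem:ratio}}\label{section:proof}

\subsection{Uniqueness of the twisted measure}
Until Subsection \ref{subsection:proofs} we assume that $\mu$ is divergent.

\begin{definition}
A probability $\nu_*$ on $\HH_\rho$ is \emph{twisted} if $\int h(x)^2\,d\nu_*(h)=1$ for every $x\in\Gamma$.
\end{definition}

Since $Q\one=\one$, the excessive function $h^2$ is $Q$-harmonic for $\nu_*$-almost every $h$.

We have two sources of twisted measures. For $\lambda>\rho$ let $\nu_\lambda$ be the law of $G_\lambda(\cdot,y)/G_\lambda(y)\in\HH_\lambda$ when $y$ has law $K_\lambda(y)/B_\lambda$. Then $\int h(x)^2d\nu_\lambda=1$ and $\int h(x)\,d\nu_\lambda=\Upsilon_\lambda(x)$. So every limit point of $\nu_\lambda$ as $\lambda\downarrow\rho$ is twisted, and has barycentre $\Upsilon$.

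For the second source, let $(Y_n)$ be the random walk driven by $q$. Write $\PP_x$ for its law when started at $x$, and $\PP=\PP_e$. The functions $h_y^2$ are its Martin kernels. By the theorem on convergence to the Martin boundary \cite[Chapter 7]{WoessBook}, $h_{Y_n}$ converges almost surely to some $h_+\in\HH_\rho$. Moreover, if $\nu$ is the law of $h_+$ under $\PP$, then its law under $\PP_x$ is $h(x)^2d\nu(h)$. In particular $\nu$ is twisted.

Let $A\ni e$ be finite, and let $N_A$ be the time of the last visit to $A$. Decompose $\PP_y(h_+\in dh)$, for $y\in A$, according to the last visit, and invert $K_A$. For $x\in A$ this gives
\begin{equation}\label{eq:lastexit}
\begin{split}
\PP_x(h_+\in dh,\ Y_n\notin A\ \forall n\ge1)&=\kappa\,(K_A^{-1}h^2)(x)\,d\nu(h),\\
\PP(h_+\in dh,\ Y_{N_A}=x)&=K(x)\,(K_A^{-1}h^2)(x)\,d\nu(h).
\end{split}
\end{equation}

\begin{proposition}\label{prop:unique}
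The measure $\nu$ is the only twisted measure. Consequently $\nu_\lambda\to\nu$ as $\lambda\downarrow\rho$, and $\Upsilon(x)=\int h(x)\,d\nu(h)$.
\end{proposition}

\begin{proof}
Put $\Xi=\int h\,d\nu$ and $m_A=K_A^{-1}\one$. As $A\uparrow\Gamma$, the function $\Xi$ is the pointwise limit of
$$
\Xi_A(x)=\EE\,h_{Y_{N_A}}(x)=\sum_yG(x,y)G(y)m_A(y).
$$
The Cauchy--Schwarz inequality and $Km_A\le1$ give $\Xi_A\le1$. Also $(\rho-P)\Xi_A(x)=G(x)m_A(x)$. This tends to $0$, because $\kappa m_A(x)\le\PP_x(Y_1\notin A)$. Hence $P\Xi=\rho\Xi$.

Let $\nu_*$ be twisted. Choose a random pair $(h,y)$ with law $K(y)(K_A^{-1}h^2)(y)\,d\nu_*(h)$. Then $h$ has law $\nu_*$. Also $y$ has law $K(y)m_A(y)$, which is the law of $Y_{N_A}$. For $x\in A$ we have $\EE[h_y(x)^2\mid h]=h(x)^2$, and so $\EE[h_y(x)\mid h]\le h(x)$. Letting $A\uparrow\Gamma$ gives $\Xi\le\int h\,d\nu_*$. The difference of these two functions is $\rho$-superharmonic and vanishes at $e$, so they are equal.

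It follows that the non-negative variable $h(x)-\EE[h_y(x)\mid h]$ has mean tending to $0$. As $h(x)$ is bounded on $\HH_\rho$,
$$
\EE\,(h(x)-h_y(x))^2=2\,\EE\big[h(x)\big(h(x)-\EE[h_y(x)\mid h]\big)\big]\to0 .
$$
The law of $h_y$ tends to $\nu$, and therefore $\nu_*=\nu$.
\end{proof}

\begin{definition}\label{def:volume}
With the convention $\infty\cdot0=0$, set
$$
V=\iint\theta s\,d\nu\,d\nu=\frac1{2\kappa}\iint\theta(f,h)\sum_wq(w)(f(w)-h(w))^2\,d\nu(f)\,d\nu(h).
$$
\end{definition}

By (\ref{eq:tempered}) we have $\kappa\iint s\,d\nu\,d\nu=1-\sum_w q(w)\Upsilon(w)^2\ge\eta$. Since $\theta\ge1/G(e)$, it follows that $V>0$.

\subsection{Two bounds for $B_\lambda$}

\begin{proposition}\label{prop:triangle}
We have $\liminf_{\lambda\downarrow\rho}T_\lambda/B_\lambda^3\ge V$.
\end{proposition}

\begin{proof}
Let $\lambda>\rho$ and $\sigma_{x,y}=K_\lambda^{-1}\big(G_\lambda(\cdot,x)G_\lambda(\cdot,y)\big)\ge0$. Then $G_\lambda^2(x,y)=B_\lambda\sum_z\sigma_{x,y}(z)$. Translating $z$ to $e$, and then using (\ref{eq:thetax}), we get
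$$
T_\lambda=B_\lambda\sum_{y,z}G_\lambda(y)\sigma_{e,y}(z)=B_\lambda\sum_{x,y}G_\lambda(x,y)\sigma_{x,y}(e)=B_\lambda^3\iint\theta_\lambda s_\lambda\,d\nu_\lambda\,d\nu_\lambda .
$$
For finite $A$, inequality (\ref{eq:basic}) bounds the integrand from below by
$$
\frac1{2\kappa_\lambda}\max\big(0,\langle f^2,(K_\lambda)_A^{-1}h^2\rangle\big)^{1/2}\sum_{w\in A}q_\lambda(w)(f(w)-h(w))^2 .
$$
This expression is continuous on $\HH_1\times\HH_1$, and it converges uniformly as $\lambda\downarrow\rho$. Apply Proposition \ref{prop:unique}, and then let $A\uparrow\Gamma$.
\end{proof}

The opposite bound rests on the next proposition, whose proof takes up Sections \ref{section:naim} and \ref{section:lln}.

\begin{proposition}\label{prop:lln}
If $V<\infty$, then both $k^{-1}\tau(Y_k)$ and $k^{-1}\inf_{n\ge k}\tau(Y_n)$ converge to $\kappa V$ in probability as $k\to\infty$.
\end{proposition}

\begin{proposition}\label{prop:lower}
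If $V<\infty$ then $\liminf_{\lambda\downarrow\rho}\delta_\lambda B_\lambda\ge1/(2V)$.
\end{proposition}

\begin{proof}
Fix $0<\epsilon<1/10$. Put $v=\kappa V$ and $k=\lfloor\epsilon/(v\delta_\lambda)\rfloor$, so that $k\to\infty$ as $\lambda\downarrow\rho$. We will bound the probability that the $q_\lambda$-walk is killed in about $k$ steps. For this we need a set $A$ that the $q$-walk occupies before time $k$, and a set $D$ that it reaches at time $k$.

Let $W=\{\tau\le(1-\epsilon)vk\}$. By Proposition \ref{prop:lln}, the probability $\pi_k$ that $Y_n\in W$ for some $n\ge k$ tends to $0$. Also $\PP(Y_n\in W)\to1$ uniformly in $n\le(1-2\epsilon)k$. Let $A$ consist of those $x\in W$ from which, with probability at least $1/2$, the walk makes at most $k$ visits to $W$. By the strong Markov property, the expected number of visits to $A$ from any starting point is at most $2k$. By the Markov property, $\PP(Y_n\in W\setminus A)\le2\pi_k$ for every $n$. So for large $k$,
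$$
K\one_A(e)\ge(1-3\epsilon)\kappa k,\qquad\EE\,K\one_A(Y_k)\le2\kappa k\pi_k .
$$
For large $k$ we may therefore choose a finite set $D$ with
$$
\PP(Y_k\in D)\ge1-\epsilon^2,\qquad\tau\le(1+\epsilon)vk\ \text{ and }\ K\one_A\le\epsilon\kappa k\ \text{ on }D.
$$
Let $m=K_D^{-1}\one$. By (P2) we have $m\ge0$, $Km\le1$ and $Km(e)\ge1-\epsilon^2$.

The function
$$
F=\frac{\epsilon\kappa k+K_\lambda\one_{\Gamma\setminus A}}{B_\lambda}=1+\frac{\epsilon\kappa k-K_\lambda\one_A}{B_\lambda}
$$
is excessive for $Q_\lambda$. Since $K_\lambda\le K$ entrywise, on $D$ we have $F\ge1\ge K_\lambda m$. Property (P3) for $Q_\lambda$ gives $F(e)\ge K_\lambda m(e)$, that is,
$$
\frac{K_\lambda\one_A(e)-\epsilon\kappa k}{B_\lambda}\le1-K_\lambda m(e).
$$
By (\ref{eq:convex}), the ratio $K_\lambda(x)/K(x)$ is at least $1-2\epsilon$ on $A$, and at least $1-2\epsilon(1+\epsilon)$ on $D$. Hence $(1-6\epsilon)\kappa k/B_\lambda\le2\epsilon+3\epsilon^2$. As $\kappa k\delta_\lambda\to\epsilon/V$, we conclude that
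$$
\liminf_{\lambda\downarrow\rho}\delta_\lambda B_\lambda\ge\frac{1-6\epsilon}{(2+3\epsilon)V}.
$$
Now let $\epsilon\to0$.
\end{proof}

\subsection{Proofs of the theorems}\label{subsection:proofs}
Write $r_n=\rho^{-n}p_n(e,e)$. By the spectral theorem $r_{2n}$ is non-increasing.

\begin{proof}[Proof of Theorem \ref{theorem:ratio}]
Choose an odd $m$ with $c=p_m(e,e)>0$. The operator $P^m-cI$ has non-negative entries, so its norm is the top of its spectrum, namely $\rho^m-c$. Thus $-\rho$ is not in the spectrum of $P$. The spectral measures of the unit vectors $P^n\delta_e/\|P^n\delta_e\|_2$ therefore concentrate at $\rho$. For continuous $\varphi$, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:concentrate}
(\varphi(P)P^{2n})(e,x)=\varphi(\rho)p_{2n}(e,x)+o(p_{2n}(e,e)).
\end{equation}
Let $\psi_n(x)=p_n(e,x)/p_n(e,e)$, and note that $0\le\psi_{2n}\le1$. Taking $\varphi(t)=t$ shows that $r_{2n+1}/r_{2n}\to1$, that $\psi_{2n+1}-\psi_{2n}\to0$ pointwise, and that every pointwise limit point $\psi$ of $(\psi_{2n})$ satisfies $P\psi=\rho\psi$.

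Apply Lemma \ref{lemma:comparison} to $v=G_\lambda P^n\delta_e$, and (\ref{eq:concentrate}) to $\varphi(t)=(\lambda-t)^{-2}$. This gives $\psi\ge\Upsilon_\lambda$ for each $\lambda>\rho$, and so $\psi\ge\Upsilon$. If $\mu$ is divergent then $P\Upsilon=\rho\Upsilon$ by Corollary \ref{cor:upsilon}. Since $\psi(e)=\Upsilon(e)$, the minimum principle gives $\psi=\Upsilon$. Hence $\psi_n\to\Upsilon$, and the first statement follows.

If $\mu$ is convergent then $P\Upsilon\ne\rho\Upsilon$. So $\psi_n$ does not tend to $\Upsilon$, and (\ref{eq:woess}) fails with $y=e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:llt}]
We use the identities
\begin{equation}\label{eq:series}
\frac{d}{d\lambda}\delta_\lambda=B_\lambda,\qquad\frac d{d\lambda}B_\lambda^{-2}=\frac{4T_\lambda}{B_\lambda^3},\qquad\lambda^2B_\lambda=\sum_{n=0}^\infty(n+1)r_n(\rho/\lambda)^n .
\end{equation}
Suppose that $\mu$ is convergent, or that it is divergent with $V=\infty$. Then $B_\lambda=o((\lambda-\rho)^{-1/2})$, trivially in the first case and by Proposition \ref{prop:triangle} in the second. Taking $\lambda=\rho(1+1/n)$ in the series gives $n^2r_{2n}=O(B_\lambda)=o(\sqrt n)$. Since $\rho^{-n}p_n(x,y)\le r_{2\lfloor n/2\rfloor}$, the limit is $0$.

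Suppose now that $\mu$ is divergent and $V<\infty$. Proposition \ref{prop:triangle} gives $B_\lambda^{-2}\ge(4V-o(1))(\lambda-\rho)$. Integrating, $\delta_\lambda\le(1+o(1))\sqrt{(\lambda-\rho)/V}$. Proposition \ref{prop:lower} now gives the matching lower bound for $B_\lambda$, so that
\begin{equation}\label{eq:Basymp}
B_\lambda\sim\frac1{2\sqrt{V(\lambda-\rho)}},\qquad\delta_\lambda\sim\sqrt{\frac{\lambda-\rho}V}.
\end{equation}
Put $C=\rho^{3/2}/(2\sqrt{\pi V})$. Karamata's Tauberian theorem \cite[XIII.5]{Feller}, applied to the series in (\ref{eq:series}), gives $\sum_{n\le N}(n+1)r_n\sim2C\sqrt N$.

For $b>1$ the sum over $N<n\le bN$ is therefore asymptotic to $2C(\sqrt b-1)\sqrt N$. Recall that $r_{2n}$ is monotone and that $r_{2n+1}\sim r_{2n}$. So, up to factors $1+o(1)$, this sum lies between $r_{2\lceil bN/2\rceil}(b^2-1)N^2/2$ and $r_{2\lfloor N/2\rfloor}(b^2-1)N^2/2$. Letting $b\downarrow1$ gives $r_n\sim Cn^{-3/2}$. The case of general $x,y$ follows from Theorem \ref{theorem:ratio}.
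\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
Theorem \ref{theorem:llt} shows that (i) and (ii) each hold exactly when $\mu$ is divergent and $V<\infty$. Condition (iii) implies this by Proposition \ref{prop:triangle}. Conversely, summing (i) shows that $B_\lambda$ has order $(\lambda-\rho)^{-1/2}$ and that $T_\lambda$ has order $(\lambda-\rho)^{-3/2}$.
\end{proof}

\section{Two-sided paths: preliminaries}\label{section:naim}

In this section and the next, $\mu$ is divergent and $V<\infty$. The last assertion of the following lemma is classical \cite{Naim}, \cite{Silverstein}, but we need the uniform estimate.

\begin{lemma}\label{lemma:naim}
Let $F$ be excessive and let $A\ni e$ be finite. Put $X_n=F(Y_n)/K(Y_n)$ and $X_n^A=\Theta_A(F,h_{Y_n}^2)$. Then $X_n^A\le X_n$. For $\epsilon>0$, on the event $\Theta(F,h_+^2)<\infty$, we have
$$
\PP\big(X_n>X_n^A+\epsilon\text{ for some }n\ge N_A\mid h_+\big)\le\frac{\Theta(F,h_+^2)-\Theta_A(F,h_+^2)}\epsilon .
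$$
Moreover $X_n\to\Theta(F,h_+^2)\in[0,\infty]$ almost surely.
\end{lemma}

\begin{proof}
We have $X_n^A=R_AF(Y_n)/K(Y_n)\le X_n$. Let $D$ be a finite subset of $\{x:F(x)-R_AF(x)>\epsilon K(x)\}$, and put $A'=A\cup D$. The sets $A$ and $D$ are disjoint. If the walk visits $D$ after time $N_A$, then its last visit to $A'$ is in $D$. By (\ref{eq:lastexit}), given $h_+=h$ this has probability
$$
\sum_{x\in D}K(x)(K_{A'}^{-1}h^2)(x)\le\frac{\langle F-R_AF,K_{A'}^{-1}h^2\rangle}\epsilon=\frac{\Theta_{A'}(F,h^2)-\Theta_A(F,h^2)}\epsilon .
$$
Letting $D$ increase proves the inequality. For the last assertion, note that $X_n^A\to\Theta_A(F,h_+^2)$ almost surely, and let $A\uparrow\Gamma$.
\end{proof}

Extend the walk to a two-sided path $(Y_j)_{j\in\mathbb Z}$ with $Y_0=e$ and independent increments of law $q$. The shift $S:(Y_j)\mapsto(Y_1^{-1}Y_{j+1})$ preserves $\PP$ and is ergodic. As $q$ is symmetric, the backward path is an independent $q$-walk. Let $h_-$ be its limit, and put
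$$
\theta_0=\theta(h_-,h_+),\qquad\ell_j=h_+(Y_j)/h_-(Y_j).
$$
The group acts on $\HH_\rho$ by $\gamma h=h(\gamma^{-1}\cdot)/h(\gamma^{-1})$. Under $S^j$ the functions $h_\pm$ are replaced by $Y_j^{-1}h_\pm$. We have
\begin{equation}\label{eq:equivariance}
d\gamma_*\nu(h)=h(\gamma)^2d\nu(h),\qquad\theta(\gamma f,\gamma h)=\frac{\theta(f,h)}{f(\gamma^{-1})h(\gamma^{-1})}.
\end{equation}

\begin{lemma}\label{lemma:pair}
Almost surely, $\ell_n^{-1}$ and $\ell_{-n}$ decay exponentially as $n\to\infty$, the function $h_-h_+$ equals $KL(h_-h_+)$, and $\theta_0<\infty$.
\end{lemma}

\begin{proof}
The pair $(Y_n,h_+)$ has law $q^{\ast n}(x)h(x)^2d\nu(h)$, and is independent of $h_-$. By Proposition \ref{prop:unique} and (\ref{eq:tempered}),
$$
\EE\,\ell_{-n}=\EE\,\ell_n^{-1}=\sum_xq^{\ast n}(x)\Upsilon(x)^2=\EE\,Q^n(h_-h_+)(e)\le(1-\eta)^n .
$$
The Borel--Cantelli lemma gives the first claim. The $Q$-harmonic function $\lim_nQ^n(h_-h_+)$ vanishes at $e$, hence everywhere, so (P1) gives the second.

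Since $V<\infty$, we have $s=0$ almost everywhere on the set $\{\theta=\infty\}$. This set is $\Gamma$-invariant, and $\nu$ is quasi-invariant. So almost every pair $(f,h)$ in it has $L(fh)=0$ identically. By the second claim the set is null.
\end{proof}

\begin{lemma}\label{lemma:joint}
As $\min(i,m)\to\infty$ we have $\sup_{n\ge m}|\theta(h_{Y_{-i}},h_{Y_n})-\theta_0|\to0$ in probability.
\end{lemma}

\begin{proof}
Condition on the backward path, and apply Lemma \ref{lemma:naim} to $F_i=h_{Y_{-i}}^2$. By (\ref{eq:thetax}) we have $X_n=\theta(h_{Y_{-i}},h_{Y_n})^2$. The same lemma, applied to the backward walk and the function $h_+^2$, gives
$$
\Theta(F_i,h_+^2)=h_+(Y_{-i})^2/K(Y_{-i})\to\theta_0^2\quad\text{almost surely.}
$$
Write $\Theta_A(h_-^2,h_+^2)=\theta_0^2-d_A$. Both $X_n^A$ and $\Theta_A(F_i,h_+^2)$ tend to this number almost surely as $i,n\to\infty$. Hence
$$
\limsup_{i,m\to\infty}\PP\Big(\sup_{n\ge m}|X_n-\theta_0^2|>3\epsilon\Big)\le\PP(d_A>\epsilon)+\EE\min(1,d_A/\epsilon).
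$$
The right-hand side tends to $0$ as $A\uparrow\Gamma$.
\end{proof}

\section{Two-sided paths: linear growth of $\tau$}\label{section:lln}

We write $\tau(Y_k)$ as an integral over a third boundary point $h$. We then sort the points $h$ by the time at which they branch from the path, and apply the ergodic theorem.

Put $\theta_\pm(h)=\theta(h_\pm,h)$. These are finite and positive for $\PP\otimes\nu$-almost every pair of a path and a point $h$. Define a random measure $\beta$ on $\HH_\rho$, and functions $M_{i,j}$, by
$$
d\beta(h)=\frac{\theta_-(h)\theta_+(h)}{\theta_0}\,d\nu(h),\qquad M_{i,j}(h)=\frac{h(Y_i)h(Y_j)}{G(Y_i,Y_j)}\cdot\frac{\theta_0}{\theta_-(h)\theta_+(h)}.
$$
Proposition \ref{prop:unique} says that
\begin{equation}\label{eq:tauint}
\tau(Y_k)=\int M_{0,k}\,d\beta .
\end{equation}
Let $t(h)=\theta_+(h)/\theta_-(h)$ and $J(h)=\max\{j:\ell_j\le t(h)\}$, which exists by Lemma \ref{lemma:pair}. Write $\beta_j$ for the restriction of $\beta$ to $\{J=j\}$, and $|\beta_j|$ for its mass.

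These objects are equivariant, by (\ref{eq:equivariance}). Replacing the path by its image under $S^j$, and $h$ by $Y_j^{-1}h$, carries $\beta_{i+j}$ to $\beta_i$ and $M_{i+j,i'+j}$ to $M_{i,i'}$. In particular $|\beta_j|=|\beta_0|\circ S^j$.

\begin{lemma}\label{lemma:mass}
We have $\EE|\beta_0|=\kappa V$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma:naim}, along a third independent walk, to the excessive functions $h_-^2$, $h_+^2$ and $h_-h_+$. It shows that $\theta_-(h)\theta_+(h)=\Theta(h_-h_+,h^2)$ for $\nu$-almost every $h$. By Lemma \ref{lemma:pair} and (\ref{eq:energy}),
$$
d\beta(h)=\sum_z\sigma(z)h(z)^2d\nu(h),\qquad\text{where }\sigma=L(h_-h_+)/\theta_0 .
$$
So $|\beta_0|=\sum_z\sigma(z)w_0(z)$, where $w_j(z)=\int_{\{J=j\}}h(z)^2d\nu(h)$. Note that $\sum_jw_j(z)=1$.

For a finite set $A\ni e$, let $w_j^A(z)$ be the indicator that $j$ is the last time at which the path lies in $zA$. Then $\sum_jw_j^A(z)$ is the indicator that the path meets $zA$, and this increases to $1$ as $A\uparrow\Gamma$. By equivariance and the invariance of $\PP$ under $S$,
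$$
\EE\sum_{z,j}\sigma(z)w_0(z)w_j^A(z)=\EE\sum_{z,j}\sigma(z)w_{-j}(z)w_0^A(z)=\EE\sum_z\sigma(z)w_0^A(z).
$$
The left-hand side increases to $\EE|\beta_0|$.

On the right-hand side only those $z$ with $x=z^{-1}\in A$ contribute. Translate the path by $x$, so that it is at $x$ at time $0$, and call its backward and forward limits $f$ and $h$. Then $\sigma(z)=s(f,h)/\theta(f,h)$, and $w_0^A(z)$ is the indicator that the translated path avoids $A$ at positive times. The limit $f$ has law $f(x)^2d\nu(f)$, and is independent of the forward path. By (\ref{eq:lastexit}) the right-hand side equals
$$
\kappa\iint\frac{s(f,h)}{\theta(f,h)}\sum_{x\in A}f(x)^2(K_A^{-1}h^2)(x)\,d\nu(f)\,d\nu(h).
$$
The inner sum is $\Theta_A(f^2,h^2)$, which increases to $\theta(f,h)^2$. So the limit is $\kappa V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lln}]
By Lemma \ref{lemma:mass} and the ergodic theorem, $I_k=\sum_{0\le j<k}|\beta_j|$ satisfies $I_k/k\to\kappa V$ almost surely. We compare (\ref{eq:tauint}) with $I_k$.

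By (\ref{eq:thetax}),
$$
M_{-i,n}(h)=\frac{h(Y_{-i})}{G(Y_{-i})\theta_-(h)}\cdot\frac{h(Y_n)}{G(Y_n)\theta_+(h)}\cdot\frac{\theta_0}{\theta(h_{Y_{-i}},h_{Y_n})}.
$$
The first two factors tend to $1$ almost everywhere, by Lemma \ref{lemma:naim}. With Lemma \ref{lemma:joint}, this shows that $\Delta_{i,m}=\sup_{n\ge m}|M_{-i,n}-1|$ tends to $0$ in $\PP\otimes\nu$-measure as $\min(i,m)\to\infty$. The measure $d\beta_0\,d\PP$ is finite and absolutely continuous with respect to $\PP\otimes\nu$. So, for fixed $C\ge1$, the random variable
$$
E_k=\sum_{0\le j<k}\int\min\Big(C,\sup_{n\ge k}|M_{0,n}-1|\Big)d\beta_j
$$
satisfies
$$
\EE\,E_k=\sum_{0\le j<k}\EE\int\min(C,\Delta_{j,k-j})\,d\beta_0=o(k).
$$
By (\ref{eq:tauint}) we have $\inf_{n\ge k}\tau(Y_n)\ge I_k-E_k$. This is the required lower bound.

For the upper bound we must dominate $M_{0,k}$. By (\ref{eq:basic}), $h(x)\le G(e)\theta_\pm(h)/h_\pm(x)$ for every $x$ and either sign. Use both signs at $x=e$ and at $x=Y_k$. We obtain
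\begin{equation}\label{eq:domination}
M_{0,k}(h)\le Z_k\min(1,t(h))\min\Big(1,\frac{\ell_k}{t(h)}\Big),\qquad Z_k=\frac{G(e)^2\,\theta_0}{G(Y_k)h_+(Y_k)}.
\end{equation}
The family $(Z_k)$ is tight. Indeed $Z_k=G(e)^2(\theta_0\circ S^k)\,h_-(Y_k)/G(Y_k)$, and $h_-(Y_k)/G(Y_k)\to\theta_0$ almost surely by Lemma \ref{lemma:naim}.

If $J(h)=j$ then $\ell_j\le t(h)<\ell_{j+1}$. So by (\ref{eq:domination}), the terms $\beta_j$ with $j<0$ or $j\ge k$ contribute at most $Z_k(U^-+U^+\circ S^k)$ to $\tau(Y_k)$, where
$$
U^-=\sum_{j<0}\ell_{j+1}|\beta_j|,\qquad U^+=\sum_{j\ge0}\ell_j^{-1}|\beta_j|.
$$
Both sums are almost surely finite, by Lemma \ref{lemma:pair} and because $|\beta_j|=o(|j|)$. On the event $Z_k\le C$ we have $M_{0,k}\le C$, and hence
$$
\tau(Y_k)\le I_k+E_k+C(U^-+U^+\circ S^k).
$$
After division by $k$, the right-hand side tends to $\kappa V$ in probability. Since $\sup_k\PP(Z_k>C)\to0$ as $C\to\infty$, the proof is complete.
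\end{proof}

\section{Further context for the constant $V$}\label{section:context}

\subsection{The free group}
Let $\mu$ be uniform on the four standard generators of the free group of rank two. This walk has period two, but aperiodicity was not used to obtain (\ref{eq:Basymp}). By \cite{Kesten},
$$
\rho=\frac{\sqrt3}2,\qquad G_\lambda(e)=\frac3{\lambda+\sqrt{4\lambda^2-3}},\qquad G(x)=2\sqrt3\cdot3^{-|x|/2}.
$$
Hence $\kappa=20/3$, and $q$ gives mass $1/6$ to $e$ and mass $5/24$ to each generator. The twisted measure is the uniform measure on the ends of the tree. Its barycentre is $\Upsilon(x)=(1+|x|/2)3^{-|x|/2}$, the spherical function that appears in \cite[Section 8]{Dougall}.

Two ends with the same first letter have $s=0$. Two ends with different first letters have $s=1/24$ and $\theta=1/(2\sqrt3)$, and such pairs have measure $3/4$. Thus $V=1/(64\sqrt3)$, and (\ref{eq:Basymp}) reads $\delta_\lambda\sim8\cdot3^{1/4}\sqrt{\lambda-\rho}$. This agrees with the formula for $G_\lambda(e)$.

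\subsection{Amenable normal subgroups}
The formula for $V$ also gives algebraic obstructions to the $n^{-3/2}$ law.

\begin{proposition}
If $\Gamma$ has an infinite amenable normal subgroup $N$, then $p_n(x,y)=o(\rho^nn^{-3/2})$.
\end{proposition}

\begin{proof}
We may assume that $\mu$ is divergent. The operator $\bar P$ of the induced walk on $\Gamma/N$ has norm $\rho$, because $N$ is amenable \cite{Kesten}. Let $v=G_\lambda\delta_e/\sqrt{B_\lambda}$, and let $\bar v(yN)$ be the $\ell^2$ norm of $v$ on the coset $yN$. By the Cauchy--Schwarz inequality,
$$
\psi_\lambda(x):=\sum_{yN}\bar v(yN)\bar v(yxN)\ge\Upsilon_\lambda(x).
$$
Therefore $\langle\bar P\bar v,\bar v\rangle\ge\langle Pv,v\rangle=\lambda-G_\lambda(e)/B_\lambda\to\rho$, and so $\|\bar P\bar v-\rho\bar v\|_2\to0$. Any limit point $\psi$ of $\psi_\lambda$ thus has $P\psi=\rho\psi$ and $\psi\ge\Upsilon$. The minimum principle gives $\psi=\Upsilon$, whence $\Upsilon=1$ on $N$.

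For $x\in N$ the variable $h(x)$ has first and second moments equal to $1$ under $\nu$. So almost every $h$ equals $1$ on $N$. For finite $A\subset N$ we then have $\Theta_A(f^2,h^2)=\langle\one,K_A^{-1}\one\rangle\ge|A|/\|K\|$. Hence $\theta=\infty$ almost everywhere, and $V=\infty$.
\end{proof}

We do not know which walks on, say, a mapping class group are divergent with $V<\infty$. Our arguments say nothing about the existence of ratio limits for convergent walks, and they use the symmetry of $\mu$ throughout.

\end{document}
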